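\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}

\title{Reverse data processing inequalities for von Neumann algebras and a Planckian bound on the Markov length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound from above the relative entropy that is lost on restriction to a von Neumann subalgebra. If the Connes cocycle of two states lies in the subalgebra for $|t|\le T$, then at least the fraction $\tanh\pi T$ of their relative entropy survives, and this fraction is optimal. We prove a parallel inequality for the conditional mutual information. It implies that in every thermal state of every relativistic quantum field theory, the conditional mutual information across a buffer contracts by the factor $2/(1+e^{2\pi s/\beta})$ when the buffer is widened by $s$. Thus, as soon as this quantity is finite for one buffer, the Markov length is at most $\beta/2\pi$, whatever the interaction, dimension or phase. The bound is attained in chiral conformal field theory. It also yields local recovery channels with exponentially small error.
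\end{abstract}

\section{Introduction}

Let $\omega,\phi$ be states of a von Neumann algebra $\cM$ and let $\cM_1$ be a subalgebra. By the data processing inequality (DPI), the loss
\begin{equation}\label{loss}
S_\cM(\omega|\phi)-S_{\cM_1}(\omega|\phi)
\end{equation}
of relative entropy is non-negative. Improved DPIs bound it from below by the error of a recovery channel. They were found for type I algebras in \cite{FR,JRSWW,SBT}, and were extended to arbitrary von Neumann algebras in \cite{FHSW,FH,Hol} with a view to quantum field theory.

To obtain a good recovery channel from these results, one must know that \eqref{loss} is small. Petz \cite{Petz} showed that it vanishes precisely when the cocycle $[D\phi:D\omega]_t$ belongs to $\cM_1$ for all $t$. In field theory, causality typically provides this property only for a bounded range $|t|\le T$. Our first result (thm.~\ref{thm:rdpi}) says that in this case
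\begin{equation}\label{intro1}
S_{\cM_1}(\omega|\phi)\ \ge\ \tanh(\pi T)\,S_\cM(\omega|\phi).
\end{equation}
The constant is optimal for every $T$. The sufficiency part of Petz's theorem is the limit $T\to\infty$.

The most important instance of \eqref{loss} is the conditional mutual information $I(A:C|B)$. Let $B$ be a buffer of width $r$ around a region $A$, and let $C$ be the rest of space. We write $\cI(r)$ for the resulting quantity, whose type III definition is given in sec.~\ref{sec:pre}. Its decay length is called the Markov length \cite{SH}. Our main result (thms.~\ref{thm:cmi} and \ref{thm:qft}) is that for every KMS state at inverse temperature $\beta$ of a relativistic theory,
\begin{equation}\label{intro2}
\cI(r+s)\ \le\ \frac{2}{1+e^{2\pi s/\beta}}\ \cI(r).
\end{equation}
This holds for every region $A$, with no cutoff and no model-dependent constant. If $\cI(r)$ is finite for one $r$, then at temperature $\Theta$
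\begin{equation}
\text{Markov length}\ \le\ \frac{\hbar c}{2\pi k_B\Theta}.
\end{equation}
No clustering is assumed, so the bound also holds at thermal critical points, where the correlation length diverges. We prove that it is attained in $1+1$ dimensions.

The decay of $I(A:C|B)$ in Gibbs states of spin systems has been studied intensively. Kato and Brand\~ao \cite{KB} treated chains. Kuwahara \cite{Kuw} and Chen and Rouz\'e \cite{CR} treated all dimensions and temperatures, with prefactors exponential in the size of a region. Yang \cite{Yang} reduced this to the size of the boundary, by comparing with a decoupled Gibbs state and estimating a loss of the form \eqref{loss}. The global Markov property of short-range spin systems is the subject of the recent preprint \cite{Global}. These works concern lattice models, and neither their results nor ours contain the other. In the continuum, the rate $2\pi/\beta$ can be read off from the formula of Calabrese and Cardy \cite{CC} for two-dimensional conformal theories. We know of no earlier bound for general field theories.

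The number $2\pi$ comes from the width of the modular strip, as it does in the chaos bound \cite{MSS}. Closer to our argument are the estimates of Fredenhagen \cite{Fred} and of Borchers and Yngvason \cite{BY}. They use analyticity to compare the modular flows of two algebras on observables that stay in the smaller algebra for a long time. Those estimates concern individual observables, whereas \eqref{intro1} and \eqref{intro2} compare entropies.

Our proof starts from the analytic family used in \cite{JRSWW,FHSW,Hol} and changes it in three ways. We continue it to the strip $1/2\le\Re z\le1$, where it is in general unbounded, but where causality bounds it on a segment of the boundary. We let the modular operator of the subalgebra carry a second complex exponent, tied to the first by a conformal map. This map produces the constant $\tanh\pi T$. Finally, we insert the modular operator of a third, smaller algebra, which is what makes both sides of \eqref{intro2} free of ultraviolet divergent terms.

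Sec.~\ref{sec:pre} fixes notation and defines the conditional mutual information. Sec.~\ref{sec:int} contains the interpolation lemma. We apply it to the relative entropy in sec.~\ref{sec:rdpi} and to the conditional mutual information in sec.~\ref{sec:cmi}. Thermal states are treated in sec.~\ref{sec:qft}.

\section{Modular theory and conditional mutual information}\label{sec:pre}

\subsection{Relative modular operators}

Let $\cM$ be a $\sigma$-finite von Neumann algebra with standard Hilbert space $L^2(\cM)$ and modular conjugation $J$. The algebra also acts from the right, by $\zeta x=Jx^*J\zeta$. A faithful normal state $\omega$ has a representative $\xi_\omega$ in the natural cone and a modular group $\sigma^\omega$. Given a second such state $\phi$, write $\Delta=\Delta_{\phi,\omega}$ for the relative modular operator and $u_t=[D\phi:D\omega]_t\in\cM$ for the Connes cocycle. Then $\cM\xi_\omega$ is a core for $\Delta^{1/2}$, and
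\begin{equation}\label{mod}
\Delta^{1/2}x\xi_\omega=\xi_\phi x,\qquad \Delta^{it}x\xi_\omega=u_t\sigma^\omega_t(x)\xi_\omega\qquad(x\in\cM).
\end{equation}
Identities of this kind are most easily checked in Haagerup's model of $L^2(\cM)$. There, as for matrices, $\xi_\omega=\omega^{1/2}$, $u_t=\phi^{it}\omega^{-it}$ and $\Delta^{it}\zeta=\phi^{it}\zeta\omega^{-it}$; see \cite{Tak}.

The relative entropy is $S(\omega|\phi)=-\langle\xi_\omega|\ln\Delta\,\xi_\omega\rangle$. When it is finite,
\begin{equation}\label{der}
\omega(u_t)=\langle\xi_\omega|\Delta^{it}\xi_\omega\rangle=1-itS(\omega|\phi)+o(t).
\end{equation}
We use the following facts from \cite[ch.~5]{OP}. The relative entropy is monotone, jointly lower semi-continuous, and continuous along increasing sequences of subalgebras. If $E:\cM\to\cN$ is a faithful normal conditional expectation and $\psi=\psi\circ E$, then
\begin{equation}\label{chain}
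S_\cM(\omega|\psi)=S_\cN(\omega|\psi)+S_\cM(\omega|\omega\circ E).
\end{equation}

\medskip\noindent
{\bf Notations and conventions:} Subalgebras are unital and weakly closed. A {\em matrix subalgebra} is one isomorphic to some $M_n(\CC)$, and $\tau$ is its normalized trace. Scalar products are anti-linear in the first entry. Objects belonging to the restrictions of $\omega,\phi$ to a subalgebra $\cM_j$ carry the index $j$. Thus $\xi^j_\omega,\xi^j_\phi\in L^2(\cM_j)$, $u^j_t\in\cM_j$, and likewise $\Delta_j$. We put $S_j=S_{\cM_j}(\omega|\phi)$ and $S=S_\cM(\omega|\phi)$.

\begin{lemma}\label{lem:add}
Let $\zeta_1,\zeta_2,e$ be vectors depending on $t$, with $\|\zeta_j\|\le1=\|e\|$. Suppose $\langle\zeta_1|e\rangle=1+ia_1t+o(t)$ and $\langle e|\zeta_2\rangle=1+ia_2t+o(t)$ with $a_j$ real. Then $\langle\zeta_1|\zeta_2\rangle=1+i(a_1+a_2)t+o(t)$.
\end{lemma}
\begin{proof}
We have $\|\zeta_j-e\|^2\le2-2\Re\langle e|\zeta_j\rangle=o(t)$, and
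$\langle\zeta_1|\zeta_2\rangle=\langle\zeta_1|e\rangle+\langle e|\zeta_2\rangle-1+\langle\zeta_1-e|\zeta_2-e\rangle$.
\end{proof}

In particular, expansions such as \eqref{der} add up when unitaries are multiplied inside an expectation value.

\subsection{Conditional mutual information}

For commuting algebras $\cA,\cB$, the mutual information $I(\cA:\cB)$ is the relative entropy between the state $a\otimes b\mapsto\omega(ab)$ of $\cA\bar\otimes\cB$ and the product of its marginals. It is $+\infty$ if that state is not normal.

Fix a faithful normal state $\omega$ of $\cM$. Let $\cF\subset\cN\subset\cM$, with $\cF$ a matrix subalgebra. Then $\cM=\cF\otimes(\cF'\cap\cM)$, and we let $E=\tau\otimes{\rm id}$ be the expectation onto $\cF'\cap\cM$. Define
\begin{equation}\label{cmi}
\begin{split}
\cI(\cF;\cN)&=I(\cF:\cF'\cap\cM)-I(\cF:\cF'\cap\cN)\\
&=S_\cM(\omega|\omega\circ E)-S_\cN(\omega|\omega\circ E).
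\end{split}
\end{equation}
If $\cF,\cN,\cM$ describe finite systems $A,AB,ABC$, this is $I(A:C|B)$. For an arbitrary subalgebra $\cA\subset\cN$, let $\cI(\cA;\cN)\in[0,\infty]$ be the supremum of $\cI(\cF;\cN)$ over the matrix subalgebras $\cF\subset\cA$. Note that $A$, $B$ and $C$ are allowed to touch.

The next lemma expresses $\cI$ through mutual informations of separated systems. Its first part is the duality of the conditional entropy, a case of the relations in \cite{Xu,MP}. Commutants are taken on $L^2(\cM)$, and $\omega$ is extended by $\xi_\omega$.

\begin{lemma}\label{lem:dual}
(a) Let $H(\cF)$ be the von Neumann entropy of $\omega|_\cF$. Then
\[
I(\cF:\cF'\cap\cN)+I(\cF:\cN')=2H(\cF).
\]
Consequently $I(\cF:\cF'\cap\cN)$ is norm continuous on faithful normal states.

(b) We have $\cI(\cA;\cN)\le I(\cA:\cN')$. If the right side is finite and $\cA$ is a hyperfinite factor, then
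\begin{equation}\label{sep}
\cI(\cA;\cN)=I(\cA:\cN')-I(\cA:\cM').
\end{equation}
\end{lemma}
\begin{proof}
(a) Cutting down by the support of $\omega|_{\cN'}$, we may assume that $\xi_\omega$ is cyclic for $\cN$. Write the Hilbert space as $\CC^n\otimes\mathcal L$, so that $\cN=M_n(\CC)\otimes\cB$ and $\cN'=1\otimes\cB'$. Let $\chi,\chi'$ be the restrictions of $\omega$ to $\cB,\cB'$, and let $D=d\chi/d\chi'$ be their spatial derivative on $\mathcal L$. Then
\[
d(\tau\otimes\chi)/d\chi'=n^{-1}\otimes D,\qquad d(\tau\otimes\chi')/d\chi=n^{-1}\otimes D^{-1}.
\]
By the formula for the relative entropy in terms of spatial derivatives \cite[ch.~5]{OP}, the finite numbers $S(\omega|\tau\otimes\chi)$ and $S(\omega|\tau\otimes\chi')$ equal $\ln n\mp\langle\xi_\omega|(1\otimes\ln D)\xi_\omega\rangle$. So they add up to $2\ln n$. Each exceeds the corresponding mutual information by $\ln n-H(\cF)$, which gives the identity. Both mutual informations are lower semi-continuous and their sum is continuous, so each is continuous.

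(b) By (a), $\cI(\cF;\cN)=I(\cF:\cN')-I(\cF:\cM')$. This gives the inequality. Next, $\cI(\cF;\cN)$ increases with $\cF$. Indeed, if $\cF$ is enlarged to $\cF\otimes\cF_1$, then by \eqref{chain} the increment is the quantity \eqref{cmi} for $\cF_1\subset\cF'\cap\cN\subset\cF'\cap\cM$, which is non-negative. Any $\cF\subset\cA$ is the first term of an increasing sequence of matrix subalgebras generating $\cA$. Passing to the limit along it proves \eqref{sep}.
\end{proof}

\section{Interpolation with two exponents}\label{sec:int}

Let $\omega,\phi$ be faithful normal states of $\cM$, and let $\cM_0,\cM_1$ be subalgebras. Define isometries $V_j,U_j:L^2(\cM_j)\to L^2(\cM)$ by
\[
V_j(x\xi^j_\omega)=x\xi_\omega,\qquad U_j(\xi^j_\phi x)=\xi_\phi x\qquad(x\in\cM_j).
\]
The map $U_j$ commutes with the right action of $\cM_j$. By \eqref{mod}, $\Delta^{1/2}V_j=U_j\Delta_j^{1/2}$ on the domain of $\Delta_j^{1/2}$. Let $\mathbb S=\{0<\Re z<1/2\}$. By the three lines theorem,
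\begin{equation}\label{K}
K_j(z)=\Delta^zV_j\Delta_j^{-z}
\end{equation}
extends to a family of contractions that is holomorphic on $\mathbb S$ and strongly continuous on $\overline{\mathbb S}$. Its boundary value is $K_j(1/2+it)=\Delta^{it}U_j\Delta_j^{-it}$.

Fix $T>0$. For $|t|<T$ define $s=s(t)\in\RR$ and a unitary $y_t\in\cM$ by
\begin{equation}\label{sy}
\tanh\pi s=\frac{\tanh\pi t}{\tanh\pi T},\qquad y_t=u_t\,\sigma^\omega_t(u^0_{s-t}).
\end{equation}
Then $s=\kappa t+o(t)$, where $\kappa=\coth\pi T$. For $\eta$ in the domain of $\Delta_1^{-1/2}$ put
\begin{equation}\label{f}
f_\eta(t)=\langle U_1\Delta_1^{-1/2+is}\eta\,|\,\xi_\phi y_t\rangle,\qquad|t|<T.
\end{equation}

\begin{lemma}\label{lem:int}
Let $\eta_k$ be vectors in the domain of $\Delta_1^{-1/2}$ with $\|\eta_k\|\le1$ and $|f_{\eta_k}|\le1$ on $(-T,T)$. Suppose that $f_{\eta_k}\to f$ pointwise, and that $f(t)=1+iat+o(t)$ with $a$ real. Then $a\ge0$.
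\end{lemma}
\begin{proof}
(1) For $\eta=\eta_k$ consider
\[
\Phi(z,w)=\langle U_1\Delta_1^{-\bar w}\eta\,|\,K_0(z)\Delta_0^w\xi^0_\omega\rangle,\qquad z,w\in\overline{\mathbb S}.
\]
This function is bounded and continuous, and it is holomorphic in the interior. If $\Re w=0$, then $|\Phi(z,w)|\le1$ for every $z$. For $z=1/2+it$ and $w=1/2+is$, eq.~\eqref{mod} gives
\[
K_0(z)\Delta_0^w\xi^0_\omega=\Delta^{it}U_0\Delta_0^{1/2}u^0_{s-t}\xi^0_\omega=\Delta^{1/2}\Delta^{it}u^0_{s-t}\xi_\omega=\xi_\phi y_t.
\]
Hence $\Phi(1/2+it,1/2+is(t))=f_\eta(t)$.

(2) The map $z\mapsto p=e^{2\pi i(z-1/2)}$ takes $\mathbb S$ onto the lower half-plane. It takes the line $\Re z=1/2$ to the positive axis, and the line $\Re z=0$ to the negative axis. Put $L=e^{2\pi T}$ and determine $w\in\mathbb S$ as a function of $p$ by
\[
e^{2\pi i(w-1/2)}=\frac{Lp-1}{L-p}.
\]
This is possible because the right side is an automorphism of the lower half-plane. With this substitution $\Phi(z,w)$ becomes a bounded holomorphic function $G_k(p)$.

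If $p=e^{-2\pi t}\in(L^{-1},L)$, then $w=1/2+is(t)$, so $G_k(p)=f_{\eta_k}(t)$. For all other real $p\ne0,L^{\pm1}$ the right side is negative, so $\Re w=0$. In both cases $|G_k(p)|\le1$. Thus $G_k$ lies in the unit ball of $H^\infty$ of the lower half-plane.

(3) This ball is weak$^*$ compact in $L^\infty(\RR)$. A cluster point $G$ of the $G_k$ satisfies $G(e^{-2\pi t})=f(t)$ for almost all $|t|<T$. The functions $x\mapsto G(1+x/m)^m$ belong to the same ball. As $m\to\infty$, they converge almost everywhere on $\RR$ to $e^{-iax/2\pi}$, which therefore belongs to the ball too. This exponential is the boundary value of a bounded holomorphic function on the lower half-plane only if $a\ge0$.
\end{proof}

\section{Reverse data processing inequality}\label{sec:rdpi}

\begin{theorem}\label{thm:rdpi}
Let $\omega,\phi$ be faithful normal states of $\cM$ with $S(\omega|\phi)<\infty$. Let $\cM_0\subset\cM_1\subset\cM$ be subalgebras such that
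\begin{equation}\label{hyp1}
[D\phi:D\omega]_t\,\sigma^\omega_t(\cM_0)\subset\cM_1\qquad\text{for }|t|\le T.
\end{equation}
Then
\begin{equation}\label{rdpi}
S_1-S_0\ \ge\ \tanh(\pi T)\,(S-S_0).
\end{equation}
\end{theorem}

The case $\cM_0=\CC1$ is \eqref{intro1}.

\begin{proof}
By \eqref{hyp1}, $y_t\in\cM_1$. Therefore $\xi_\phi y_t=U_1\Delta_1^{1/2}y_t\xi^1_\omega$, and \eqref{f} becomes
\[
f_\eta(t)=\langle\Delta_1^{is}\eta\,|\,y_t\xi^1_\omega\rangle.
\]
In particular $|f_\eta|\le\|\eta\|$. Let $\eta_k$ be the spectral projection of $\xi^1_\omega$ onto $\{\Delta_1\ge1/k\}$. Then $f_{\eta_k}$ converges to
\[
f(t)=\omega\big((u^1_s)^*y_t\big)=\langle\xi_\omega|(u^1_s)^*\Delta^{it}u^0_{s-t}\,\xi_\omega\rangle.
\]
By \eqref{der} and lem.~\ref{lem:add}, $f(t)=1+iat+o(t)$ with
\begin{equation}\label{a}
a=\kappa S_1-S-(\kappa-1)S_0=\kappa(S_1-S_0)-(S-S_0).
\end{equation}
Lem.~\ref{lem:int} gives $a\ge0$, which is \eqref{rdpi}.
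\end{proof}

\noindent
{\bf Remarks:} 1) The main theorem of \cite{Hol} states that $S-S_1\ge S_{\rm meas}(\omega|\omega\circ\alpha)$. Here $S_{\rm meas}$ is the measured relative entropy, and $\alpha:\cM\to\cM_1$ is the averaged rotated Petz map of $\phi$. If the cocycle lies in $\cM_1$ for $|t|\le T$, we therefore get
\[
S_{\rm meas}(\omega|\omega\circ\alpha)\le\frac{2\,S(\omega|\phi)}{1+e^{2\pi T}}.
\]

2) In finite dimensions, \eqref{hyp1} extends to all $t$ by analyticity. The theorem has content only for infinite systems.

\medskip\noindent
{\bf Example (optimality):} Let $\mathfrak A$ be the $U(1)$ current net on the line, let $\cM=\mathfrak A(0,\infty)$, and let $\phi$ be the vacuum. Its modular group acts by the dilations $x\mapsto e^{-2\pi t}x$. Let $\omega$ be the coherent state given by a Weyl unitary $W$ localized in $(1-\epsilon,1+\epsilon)$. For $|t|\le T$, the cocycle $\sigma^\phi_t(W)W^*$ lies in $\cM_1=\mathfrak A(p,q)$, where $p=(1-\epsilon)e^{-2\pi T}$ and $q=(1+\epsilon)e^{2\pi T}$. Let $\rho\ge0$ be the energy density of $\omega$, which is supported near $1$. By \cite{Longo},
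\[
S=2\pi\int x\,\rho(x)\,dx,\qquad S_1=2\pi\int\frac{(x-p)(q-x)}{q-p}\,\rho(x)\,dx.
\]
As $\epsilon\to0$, the ratio $S_1/S$ tends to $(1-e^{-2\pi T})(e^{2\pi T}-1)/(e^{2\pi T}-e^{-2\pi T})=\tanh\pi T$.

\section{Contraction of the conditional mutual information}\label{sec:cmi}

\subsection{The inequality}

The next theorem assumes something only about the modular flow of the single state $\omega$. It is not a special case of thm.~\ref{thm:rdpi}, because the cocycle between $\omega$ and $\omega\circ E$ need not be localized for any $t\ne0$.

\begin{theorem}\label{thm:cmi}
Let $\omega$ be a faithful normal state of $\cM$. Let $\cA\subset\cM_0\subset\cM_1\subset\cM$ be subalgebras such that $\sigma^\omega_t(\cM_0)\subset\cM_1$ for $|t|\le T$. Then
\begin{equation}\label{contr}
\cI(\cA;\cM_1)\ \le\ \frac{2}{1+e^{2\pi T}}\ \cI(\cA;\cM_0).
\end{equation}
\end{theorem}

It suffices to treat a matrix subalgebra $\cA=\cF\cong M_n(\CC)$. Put
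\[
\phi=\omega\circ E,\qquad\cB=\cF'\cap\cM,\qquad\cB_1=\cF'\cap\cM_1.
\]
Then $\cI(\cF;\cM_j)=S-S_j$. Since $1-\tanh\pi T=2/(1+e^{2\pi T})$, the claim is again \eqref{rdpi}.

We first introduce some operators. As $x\le n^2E(x)$ for $x\ge0$, we have $\omega\le n^2\phi$. So there is $d\in\cM_1$ with $\xi^1_\omega=d\xi^1_\phi=\xi^1_\phi d^*$. By \eqref{mod}, $\xi^1_\omega$ lies in the domain of $\Delta_1^{-1/2}$, and $\Delta_1^{-1/2}\xi^1_\omega=d^*\xi^1_\omega$. Let $d_s=(u^1_s)^*\sigma^{\phi_1}_s(d)\in\cM_1$, where $\phi_1=\phi|_{\cM_1}$. In Haagerup's notation, $d_s=\omega_1^{1/2+is}\phi_1^{-1/2-is}$. One reads off
\begin{equation}\label{ds}
\Delta_1^{-1/2+is}\xi^1_\omega=d_s^*\xi^1_\omega,\qquad d_s\xi^1_\phi=\xi^1_\omega(u^1_s)^*,\qquad\Delta_1^{is}\xi^1_\omega=\xi^1_\phi d_s^*.
\end{equation}
Let
\[
\cK=\overline{\cB_1\xi^1_\phi}=\overline{\xi^1_\phi\cB_1}=\xi_\tau\otimes L^2(\cB_1)\subset L^2(\cM_1).
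\]
The projection onto $\cK$ maps $x\xi^1_\phi$ to $E(x)\xi^1_\phi$, and $\xi^1_\phi x$ to $\xi^1_\phi E(x)$.

\begin{lemma}\label{lem:iso}
We have $E(d_s^*d_s)=1$. Hence $d_s$ is isometric on $\cK$.
\end{lemma}
\begin{proof}
For $b\in\cB_1$,
\[
\langle d^*d\xi^1_\phi|\xi^1_\phi b\rangle=\langle\xi^1_\omega|\xi^1_\omega b\rangle=\omega(b)=\phi(b)=\langle\xi^1_\phi|\xi^1_\phi b\rangle.
\]
So $d^*d\xi^1_\phi$ projects to $\xi^1_\phi$, which means $E(d^*d)=1$. Since $E$ commutes with $\sigma^{\phi_1}$, the same holds for $d_s$. Finally, $\|d_sb\xi^1_\phi\|^2=\phi(b^*E(d_s^*d_s)b)=\|b\xi^1_\phi\|^2$.
\end{proof}

\noindent
{\bf I) Proof in the presence of a decoupled state.} In this part we replace the hypothesis of the theorem by the following one. There is a faithful normal state $\psi=\psi\circ E$ with $S(\omega|\psi)<\infty$ such that
\begin{equation}\label{hyp2}
[D\psi:D\omega]_t\in\cM_1\quad\text{and}\quad\sigma^\psi_t(\cM_0)\subset\cM_1\qquad\text{for }|t|\le T.
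\end{equation}
The unitary in \eqref{sy} then factorizes as
\[
y_t=b_tm_t,\qquad b_t=[D\phi:D\psi]_t,\qquad m_t=\sigma^\psi_t(u^0_{s-t})\,[D\psi:D\omega]_t.
\]
Here $m_t\in\cM_1$ by \eqref{hyp2}. Both $\phi$ and $\psi$ are $E$-invariant, so $b_t$ lies in $\cB$ and equals the cocycle of $\omega|_\cB$ with respect to $\psi|_\cB$.

Put $\gamma_t=U_1^*(\xi_\phi b_t)$, a vector of norm at most $1$. For $x\in\cM_1$,
\[
\langle\xi^1_\phi x|\gamma_t\rangle=\phi(b_tx^*)=\phi(b_tE(x)^*)=\langle\xi^1_\phi E(x)|\gamma_t\rangle.
\]
Therefore $\gamma_t\in\cK$, and $\|d_s\gamma_t\|\le1$ by lem.~\ref{lem:iso}. Now take $\eta=\xi^1_\omega$ in \eqref{f}. Using \eqref{ds} and the fact that $U_1$ commutes with the right action of $m_t$, we find
\begin{equation}\label{key}
f_\eta(t)=\langle U_1(d_s^*\xi^1_\omega)\,|\,\xi_\phi b_tm_t\rangle=\langle\xi^1_\omega m_t^*\,|\,d_s\gamma_t\rangle.
\end{equation}
Thus $|f_\eta(t)|\le1$ for $|t|<T$.

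To expand \eqref{key} at $t=0$, we apply lem.~\ref{lem:add} with the unit vector $e=d_s\xi^1_\phi=\xi^1_\omega(u^1_s)^*$. By lem.~\ref{lem:iso} and \eqref{der},
\[
\langle e|d_s\gamma_t\rangle=\langle\xi^1_\phi|\gamma_t\rangle=\omega(b_t)=1+itS_\cB(\omega|\psi)+o(t).
\]
By \eqref{mod}, \eqref{der} and lem.~\ref{lem:add},
\[
\begin{split}
\langle\xi^1_\omega m_t^*|e\rangle&=\omega\big((u^1_s)^*m_t\big)=\langle\xi_\omega|(u^1_s)^*\Delta_{\psi,\omega}^{it}u^0_{s-t}\,\xi_\omega\rangle\\
&=1+it\big[\kappa S_1-S_\cM(\omega|\psi)-(\kappa-1)S_0\big]+o(t).
\end{split}
\]
By \eqref{chain}, $S_\cM(\omega|\psi)-S_\cB(\omega|\psi)=S$. Hence $f_\eta(t)=1+iat+o(t)$, with $a$ given by \eqref{a}. Lem.~\ref{lem:int}, applied to the constant sequence $\eta_k=\eta$, proves \eqref{rdpi}. The state $\psi$ has dropped out of the result.

\medskip\noindent
{\bf II) Proof in general.} We produce a decoupled state by swapping $\cF$ into an ancilla. Let
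\[
\tilde\cM=M_n(\CC)\otimes\cM,\qquad\tilde\cM_j=M_n(\CC)\otimes\cM_j,\qquad\tilde\cF=M_n(\CC)\otimes1,\qquad\psi=\tau\otimes\omega.
\]
Then $\psi$ is invariant under the expectation that averages over $\tilde\cF$. Also $\sigma^\psi_t(\tilde\cM_0)\subset\tilde\cM_1$ for $|t|\le T$.

Write the flip unitary of $M_n(\CC)\otimes\cF$ as $v=e^{ih}$, with $h$ self-adjoint in this algebra. Fix $0<\epsilon<T$, and a smooth approximate identity $g_k\ge0$ supported in $[-\epsilon,\epsilon]$. Put
\[
v_k=\exp\Big(i\int g_k(t)\,\sigma^\psi_t(h)\,dt\Big),\qquad\omega_k=\psi(v_k^*\,\cdot\,v_k).
\]
The cocycle $[D\psi:D\omega_k]_t=\sigma^\psi_t(v_k)v_k^*$ lies in $\tilde\cM_1$ for $|t|\le T-\epsilon$. It is differentiable in norm, so $S(\omega_k|\psi)<\infty$. By part I, the state $\omega_k$ satisfies \eqref{contr} for $\tilde\cF\subset\tilde\cM_0\subset\tilde\cM_1\subset\tilde\cM$, with $T-\epsilon$ in place of $T$.

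As $k\to\infty$, $v_k\to v$ strongly, so $\omega_k\to\tilde\omega=\psi(v^*\cdot v)$ in norm. By lem.~\ref{lem:dual}(a), the inequality passes to $\tilde\omega$. On $\tilde\cM=M_n(\CC)\otimes\cF\otimes\cB$, the state $\tilde\omega$ is the product of $\omega$ on the outer factors and $\tau$ on the middle one. Therefore $\cI(\tilde\cF;\tilde\cM_j)$ in the state $\tilde\omega$ equals $\cI(\cF;\cM_j)$ in the state $\omega$. Letting $\epsilon\to0$ completes the proof. \qed

\subsection{Local recovery}

A small value of $\cI(\cA;\cM_1)$ means that $\cA$ can be rebuilt from the rest of $\cM_1$. The argument for matrix subalgebras is a variant of that in \cite{JRSWW,FHSW}.

\begin{proposition}\label{prop:rec}
Let $\cA$ be a hyperfinite factor, and suppose that some type I factor lies between $\cA$ and $\cM_1$. Put $\cC=\cM_1'\cap\cM$. Then there is a normal unital completely positive map $R:\cM\to\cA'\cap\cM$ that fixes $\cC$ pointwise and satisfies
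\[
\|\omega-\omega\circ R\|\le2\,\cI(\cA;\cM_1)^{1/2}.
\]
\end{proposition}
\begin{proof}
(1) Let $\cF\subset\cA$ be a matrix subalgebra, and keep the notation above. With the probability density $\beta_0(t)=\pi/(1+\cosh2\pi t)$, put
\[
R_\cF(x)=\int\beta_0(t)\,E(d_t^*xd_t)\,dt.
\]
By lem.~\ref{lem:iso}, this is a unital completely positive map into $\cF'\cap\cM$ that fixes $\cC$.

The function $g(z)=\langle\xi_\omega|K_1(z)\xi^1_\omega\rangle$ is bounded by $1$. Because $\omega\le n^2\phi$, it is differentiable at $0$, with $g(\theta)=1-\theta(S-S_1)+o(\theta)$. Apply the Poisson formula for $\mathbb S$ to $1-\Re g\ge0$, and drop the term from the line $\Re z=0$:
\[
1-\Re g(\theta)\ge\int\frac{\sin2\pi\theta}{\cosh2\pi t+\cos2\pi\theta}\,\big(1-\Re g(1/2+it)\big)\,dt.
\]
Dividing by $\theta$ and letting $\theta\to0$ gives
\[
\int\beta_0(t)\,\big(2-2\Re g(1/2+it)\big)\,dt\le S-S_1.
\]
By \eqref{ds}, $g(1/2-it)=\langle u_t\xi_\omega|\xi_\phi d_t^*\rangle=\langle d_t\xi_\phi|\xi_\omega u_t^*\rangle$. The last two vectors are unit vectors representing $\phi(d_t^*\cdot d_t)$ and $\omega$. So these states are at distance at most $2(2-2\Re g(1/2-it))^{1/2}$. Jensen's inequality yields $\|\omega-\omega\circ R_\cF\|\le2\,\cI(\cF;\cM_1)^{1/2}$.

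(2) Let $\cF$ run through an increasing sequence generating $\cA$, and let $R_\infty$ be a point-ultraweak cluster point of the $R_\cF$. It has all the required properties except normality. Let $R_{\rm n}$ be its normal part. This is a completely positive $\cC$-bimodule map into $\cA'\cap\cM$, so $q=1-R_{\rm n}(1)\ge0$ commutes with $\cC$ and $\cA$. The norm is additive on normal and singular functionals. Hence
\[
\|\omega-\omega\circ R_\infty\|=\|\omega-\omega\circ R_{\rm n}\|+\omega(q).
\]
Let $P$ be a normal conditional expectation of $\cM$ onto the relative commutant of the intermediate type I factor. Its range contains $\cC$ and commutes with $\cA$. Then $R=R_{\rm n}+q^{1/2}P(\cdot)q^{1/2}$ has all the stated properties.
\end{proof}

\section{Thermal states in quantum field theory}\label{sec:qft}

Let $O\mapsto\mathfrak A(O)$ be an isotonous net of $C^*$-algebras over Minkowski space of any dimension, with $\hbar=c=1$. We assume that time translations act by automorphisms $\alpha_t$ with $\alpha_t(\mathfrak A(O))=\mathfrak A(O+te_0)$. Let $\omega$ be a KMS state at inverse temperature $\beta$, and let $\cM$ be the von Neumann algebra of its GNS representation. Then $\omega$ is faithful on $\cM$, and $\sigma^\omega_t$ extends $\alpha_{-\beta t}$.

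For an open subset $A$ of the time zero plane, bounded or not, let $\cM(A)\subset\cM$ be generated by the observables in its domain of dependence $D(A)$. Let $A_r$ be the open $r$-neighbourhood of $A$, with $A_0=A$. Put
\[
\cI(r)=\cI\big(\cM(A);\cM(A_r)\big).
\]
This is $I(A:C|B)$ for the buffer $B=A_r\setminus A$ and the exterior $C$ of $A_r$.

\begin{theorem}\label{thm:qft}
(a) For all $r\ge0$ and $s>0$,
\[
\cI(r+s)\le\frac{2}{1+e^{2\pi s/\beta}}\,\cI(r).
\]
In particular, if $\cI(r_0)<\infty$ for some $r_0$, then $\cI(r)\le2\,\cI(r_0)\,e^{-2\pi(r-r_0)/\beta}$ for all $r\ge r_0$.

(b) For every matrix subalgebra $\cF\cong M_n(\CC)$ of $\cM(A)$ and every $r>0$,
\[
\cI\big(\cF;\cM(A_r)\big)\le\frac{4\ln n}{1+e^{2\pi r/\beta}}.
\]

(c) The rate in (a) is optimal. For every $\beta$ there are a local net in $1+1$ dimensions, a KMS state and a bounded interval $A$ with the following property. The function $\cI(r)$ is finite for all $r>0$, and $\cI(r)\ge C\,e^{-2\pi r/\beta}$ for some $C>0$ and all large $r$.
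\end{theorem}
\begin{proof}
(a) A point $(x^0,\mathbf x)$ lies in $D(A_r)$ if and only if the closed ball of radius $|x^0|$ around $\mathbf x$ lies in $A_r$. Hence $D(A_r)+te_0\subset D(A_{r+s})$ for $|t|\le s$. It follows that $\sigma^\omega_t(\cM(A_r))\subset\cM(A_{r+s})$ for $|t|\le s/\beta$. Now apply thm.~\ref{thm:cmi}.

(b) Apply thm.~\ref{thm:cmi} to $\cF\subset\cM(A)\subset\cM(A_r)$. By lem.~\ref{lem:dual}(a), $\cI(\cF;\cM(A))\le2\ln n$.

(c) Let $\mathfrak B$ be the even part of the complex chiral free fermion. It is a local conformal net on the circle. Its local algebras are hyperfinite factors, and it is Haag dual on the circle. The vacuum mutual information of two disjoint intervals is a non-decreasing function $I(\lambda)$ of their cross ratio $\lambda\in(0,1)$, which we normalize so that $\lambda\to1$ when they touch.

By the result of Longo and Xu \cite{LX} for the free fermion, and by monotonicity, $I(\lambda)\le-\frac16\ln(1-\lambda)$. By the Reeh--Schlieder property, $I(\lambda)>0$. So $I$ is finite and not constant. It is left continuous, by continuity of the relative entropy along increasing sequences, and hence it is lower semi-continuous.

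Choose $\lambda_1<\lambda_2$ and $\delta>0$ with $I(\lambda_2)-\delta\lambda_2>I(\lambda_1)-\delta\lambda_1$. Let $\lambda_*$ minimize $I(\lambda)-\delta\lambda$ on $[\lambda_1,\lambda_2]$. Then $\lambda_*<\lambda_2$, and
\begin{equation}\label{slope}
I(\lambda)-I(\lambda_*)\ge\delta(\lambda-\lambda_*)\qquad(\lambda_*\le\lambda\le\lambda_2).
\end{equation}

To a double cone whose projection to one light ray is $(x_1,x_2)$, assign the algebra $\mathfrak B(e^{2\pi x_1/\beta},e^{2\pi x_2/\beta})$. Time translations then act as dilations. By the Bisognano--Wichmann property, the vacuum of $\mathfrak B$ is a KMS state at inverse temperature $\beta$, with $\cM=\mathfrak B(0,\infty)$.

Put $k=1-\lambda_*$ and $L=e^{2\pi r/\beta}$, and choose $A$ so that $\cM(A)=\mathfrak B(k,1)$. Then $\cM(A_r)=\mathfrak B(k/L,L)$. The cross ratio of $(k,1)$ and $(-\infty,0)$ is $\lambda_*$. That of $(k,1)$ and the complement of $(k/L,L)$ is
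\[
\lambda_r=1-k\Big(\frac{L-1}{L-k}\Big)^2\ \ge\ \lambda_*+\frac{k(1-k)}{L},
\]
and $\lambda_r\to\lambda_*$ as $r\to\infty$. By \eqref{sep} and Haag duality, $\cI(r)=I(\lambda_r)-I(\lambda_*)$, which is finite. By \eqref{slope}, $\cI(r)\ge\delta k(1-k)e^{-2\pi r/\beta}$ for large $r$.
\end{proof}

\begin{corollary}
Suppose that $\cM(A)$ is a hyperfinite factor, that the inclusion $\cM(A)\subset\cM(A_{r_0})$ is split, and that $\cI(r_0)<\infty$. For every $r\ge r_0$ there is a normal channel $R$ on $\cM$ that fixes $\cM(A_r)'\cap\cM$ pointwise and satisfies
\[
\|\omega-\omega\circ\Lambda\circ R\|\le\big(8\,\cI(r_0)\big)^{1/2}\,e^{-\pi(r-r_0)/\beta}
\]
for every channel $\Lambda$ that fixes $\cM(A)'\cap\cM$ pointwise.
\end{corollary}
\begin{proof}
Take $R$ from prop.~\ref{prop:rec}. Its range is fixed by $\Lambda$, so $\Lambda\circ R=R$. The estimate follows from thm.~\ref{thm:qft}(a).
\end{proof}

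Thus one operation in $A_r$ undoes, up to an exponentially small error, every operation performed in $A$.

\medskip\noindent
{\bf Remarks:} 1) Some finiteness assumption is needed in order to speak of a decay rate. For the product of $N$ copies of a theory, \eqref{sep} is multiplied by $N$. By lem.~\ref{lem:dual}(b), it is enough that the mutual information $I(\cM(A):\cM(A_{r_0})')$ across one gap be finite. For hyperfinite factors, this follows from modular $p$-nuclearity of the inclusion with $p<1$ \cite{PW}. The contraction inequality itself and part (b) need no such assumption.

2) The proof uses only that the modular flow is geometric. The same inequality therefore holds for KMS states of Killing flows on curved spacetimes, and for the vacuum in a Rindler wedge. In these cases $s$ is the Killing time for which the inner region stays inside the outer one.

3) We have shown that the constant in thm.~\ref{thm:rdpi} and the rate in thm.~\ref{thm:qft} are optimal. We do not know whether the factor $2/(1+e^{2\pi T})$ in thm.~\ref{thm:cmi} is optimal at finite $T$.

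\end{document}
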